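\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\uw}{\underline{\omega}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\theoremstyle{plain}
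\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{question}[subsubsection]{Question}

\title[Anticyclotomic $\mu$-invariants at inert primes]{Anticyclotomic $\mu$-invariants at inert primes and a supersingular independence theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime that is inert in an imaginary quadratic field. We prove Iwasawa-type formulas for the $p$-adic valuations of critical Hecke $L$-values of arbitrary weight in the anticyclotomic $\Z_p$-tower, and for the Rankin--Selberg central values of Bertolini--Darmon--Prasanna. In both cases we compute the $\mu$-invariant. These are the inert counterparts of theorems of Hida, Finis and Hsieh, and were known before only for self-dual Hecke characters of type $(1,0)$. The proof rests on an algebraic independence theorem, in characteristic $p$, for the translates of the $j$-invariant by the automorphisms of a supersingular formal group.
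\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be an imaginary quadratic field, let $p$ be an odd prime, and let $K_\infty/K$ be the anticyclotomic $\Z_p$-extension. A basic problem of Iwasawa theory is to find the $p$-adic valuations of the twists of a critical $L$-value by the finite order characters of $\Gal(K_\infty/K)$. Suppose that $p$ splits in $K$. Then Hecke $L$-values are interpolated by the measure of Katz \cite{Ka78}, and Rankin--Selberg values by that of Bertolini--Darmon--Prasanna \cite{BDP}. Weierstrass preparation expresses the valuations through two invariants $\mu$ and $\lambda$, and $\mu$ was determined by Hida \cite{Hida}, Finis \cite{Finis} and Hsieh \cite{HsMu,HsRS}.

If $p$ is inert, the relevant CM elliptic curves are supersingular, and this theory gives neither the shape of a formula nor the value of $\mu$. For self-dual Hecke characters of infinity type $(1,0)$, a formula was found by Burungale--Kobayashi--Ota \cite{BKO}, and its $\mu$-invariant was determined by Burungale--He--Kobayashi--Ota \cite{BHKO}. To our knowledge, no other case of the inert problem for these two families of $L$-values has been settled.

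In this paper we treat Hecke characters of every weight, self-dual or not (Theorem \ref{main.hecke}), and the Rankin--Selberg values (Theorem \ref{main.rs}). Both results come from one formula for the toric periods of a modular form, Theorem \ref{thm.periods}. Its geometric input is Theorem \ref{main.indep}, a supersingular counterpart of Hida's independence theorem.

\subsection{The valuation formulas}
\textbf{From now on $p$ is odd and inert in $K$.} Fix embeddings $K\subset\overline{\Q}\subset\C$ and $\overline{\Q}\subset\C_p$, and let $v$ be the valuation of $\C_p$ with $v(p)=1$. Choose $\Omega\in\C^\times$ so that $\Omega\,dw$ generates the invariant differentials of a model of $\C/\cO_K$ with good reduction at $v$. Let $\fX_n$ be the set of characters of $\Gal(K_\infty/K)$ of conductor $p^n$.

Let $k\geq1$ and $j\geq0$, and put $\kappa=k+2j$. A \emph{Hecke character of type $(k+j,-j)$} is a homomorphism $\psi\colon\A_{K,f}^\times\to\overline{\Q}^\times$ with open kernel such that $\psi(a)=a^{k+j}\bar a^{-j}$ for $a\in K^\times$. We evaluate it on a prime ideal by evaluating it on a uniformizer. Up to conjugation and the functional equation, every critical Hecke $L$-value over $K$ has the form $L(\psi^{-1},0)$.

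\begin{definition}
Let $\eta_K$ be the quadratic character of $K/\Q$.
\begin{itemize}
\item For a prime $\ell\neq p$ that does not split in $K$, put $\mu_\ell(\psi)=\min_{x\in K_\ell^\times}v(\psi_\ell(x)-1)$. Let $\mu(\psi)$ be the sum of the $\mu_\ell(\psi)$ over those such $\ell$ at which $\psi$ is ramified.
\item We call $\psi$ \emph{self-dual} if $\psi(\ell\cO_K)=\eta_K(\ell)\ell$ for almost all primes $\ell$, and \emph{residually self-dual} if this holds modulo the maximal ideal of $v$.
\end{itemize}
\end{definition}

\begin{maintheorem}\label{main.hecke}
Let $\psi$ be a Hecke character of type $(k+j,-j)$ that is trivial on $\Z_p^\times$ (for example, unramified at $p$). There are a sign $\epsilon$ and a number $\lambda_\epsilon\in\Q$ such that, for all large $n$ with $(-1)^n=\epsilon$ and all $\chi\in\fX_n$,
\[ v\left(\frac{(k+j-1)!\,\pi^j\,L(\psi^{-1}\chi^{-1},0)}{\Omega^{\kappa}}\right)=-\Big(k+j-\frac12\Big)n+\frac{\kappa p}{p^2-1}+\mu(\psi)+\frac{\lambda_\epsilon}{p^n}. \]
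If $\psi$ is not residually self-dual, this holds for both signs $\epsilon$.
\end{maintheorem}

\begin{example}
Let $\varphi$ be the Hecke character of an elliptic curve over $\Q$ with CM by $K$ and good reduction at $p$, and take $\psi=\varphi^{2j+1}\Nm^{-j}$. Local units are sent to roots of unity in $K$, so $\mu(\psi)=0$. For one parity of $n$, the central value $j!\,\pi^jL(\bar\varphi^{2j+1}\chi^{-1},j+1)/\Omega^{2j+1}$ therefore has valuation $(2j+1)\big(\frac{p}{p^2-1}-\frac n2\big)+\lambda/p^n$.
\end{example}

\begin{remark}
For self-dual $\psi$, the root number of $\psi\chi$ alternates with $n$ (see \cite{Greenberg} and \cite[\S1.1]{BHKO}). The values for the second sign then vanish, and Theorem \ref{main.hecke} is a complete answer. If $\psi$ is residually self-dual but not self-dual, we prove nothing about the second sign.
\end{remark}

\begin{maintheorem}\label{main.rs}
Suppose that $K$ has odd discriminant. Let $f$ be a newform of weight $k\geq2$, level $N\geq5$ and character $\varepsilon$. Suppose that all primes dividing $N$ split in $K$, and fix an ideal $\fN$ with $\cO_K/\fN=\Z/N$. Let $\psi$ have type $(k+j,-j)$ and conductor dividing $\fN$, with $\psi(\ell\cO_K)=\varepsilon(\ell)\ell^k$ for $\ell\nmid N$. For each sign $\epsilon$ there is $\lambda_\epsilon\in\Q$ such that, for all large $n$ with $(-1)^n=\epsilon$ and all $\chi\in\fX_n$, the central value satisfies
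\[ v\left(\frac{(k+j-1)!\,j!\,\pi^{\kappa-1}L(f,\psi^{-1}\chi^{-1},0)}{\Omega^{2\kappa}}\right)=-\kappa n+\frac{2\kappa p}{p^2-1}+\frac{\lambda_\epsilon}{p^n}. \]
\end{maintheorem}

In both formulas the first two terms depend only on $p$, $n$ and the infinity type. As in \cite{BKO,BHKO}, the remaining constant term is the $\mu$-invariant. Thus Theorem \ref{main.rs} says that $\mu=0$, with no hypothesis on $a_p(f)$, on the residual representation of $f$, or on the class number of $K$.

\subsection{Supersingular independence and comparison with other results}
Let $\F=\overline{\F}_p$, let $E_0/\F$ be a supersingular elliptic curve, and let $B=\End(E_0)\otimes\Q$. By Serre--Tate theory, a deformation of $E_0$ is the same as a deformation $(X,\rho)$ of $E_0[p^\infty]$, where $\rho$ identifies the special fiber of $X$ with $E_0[p^\infty]$. Take the universal one over $\F[[u]]$. For $g\in\Aut(E_0[p^\infty])$, let $\cE_g/\F[[u]]$ be the elliptic curve attached to $(X,g\rho)$.

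\begin{maintheorem}\label{main.indep}
Let $g_1,\dots,g_m\in\Aut(E_0[p^\infty])$, and suppose that $g_ig_{i'}^{-1}\notin\Q_p^\times B^\times$ for $i\neq i'$. Then the $j$-invariants of $\cE_{g_1},\dots,\cE_{g_m}$ are algebraically independent over $\F$.
\end{maintheorem}

The hypothesis is necessary, since otherwise two of the curves are isogenous. Computing $\mu$-invariants by algebraic independence is an idea of Sinnott \cite{Sinnott}. Hida \cite{Hida} proved the analog of Theorem \ref{main.indep} at ordinary points, using Chai's theory of Hecke-stable subvarieties, and we apply our theorem in the way that he applies his. The invariants $\mu_\ell$ are those of \cite{Finis,HsMu}. Our Eisenstein series, and the analysis of their coefficients, are modeled on Hsieh's \cite{HsNV,HsMu}.

For $\psi$ self-dual of type $(1,0)$ and unramified at $p$, Theorem \ref{main.hecke} agrees with \cite[Theorem 1.3(b)]{BHKO}. That result is proved with Rubin's theory of local units and Ratner's theorem on a definite Shimura set, and we use neither. We do use the valuation of local resolvents found in \cite{BKO}, in an extended form that is proved in Section \ref{s.res}. The CM points below are those at which Andreatta--Iovita \cite{AI} build locally analytic $p$-adic L-functions for non-split $p$; see also Kriz \cite{Kriz}. In \cite{AI} the conductor is fixed and $j$ varies, whereas here $j$ is fixed and the conductor grows.

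\begin{question}
Do these formulas have analogs for ramified $p$, or for CM fields with no $p$-ordinary CM type?
\end{question}

\subsection{Outline of the proof}
The $L$-values are computed by sums of values of $\delta^jf$, where $\delta$ is the Maass--Shimura operator, over CM points of conductor $p^n$. As $n$ grows, these points approach the boundary of the supersingular discs. There the values of $\delta^jf$ are governed by the Laurent expansion of the mod $p$ form $\theta^j\bar f$ at a supersingular point. A sum over a local Galois orbit is a resolvent. We show that, up to a negligible error, it is an explicit factor times the value of a power series over $\F$, and that this series vanishes only if $\theta$ kills the Laurent expansion. It remains to exclude cancellation between the finitely many local orbits, which is what Theorem \ref{main.indep} does.

To prove Theorem \ref{main.indep}, we pass from the supersingular point to the generic point of the Zariski closure of $(\cE_{g_i})_i$. This point is ordinary, and the closure contains a formal subtorus through it. The Galois conjugates of this subtorus form an orbit of the $p$-adic monodromy group. That orbit is Zariski dense unless two of the curves are isogenous. The technique of sweeping out a monodromy orbit by the Galois group of a generic point is used in characteristic zero by Howe--Klevdal \cite{HK}. The link between formal subtori and $p$-adic monodromy is due to Chai \cite{ChaiFam}.

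\subsection{Outline}
Section \ref{s.prelim} recalls modular forms and toric periods. Sections \ref{s.res} and \ref{s.qc} contain the local analysis. In Section \ref{s.main} we prove the formula for toric periods and Theorem \ref{main.indep}. In Section \ref{s.L} we deduce Theorems \ref{main.hecke} and \ref{main.rs}.

\subsection{Notation}
Let $W=W(\F)$ and $L=W[1/p]\subset\C_p$. Write $\cO_n=\Z+p^n\cO_K$ and $\cO_{K,\ell}=\cO_K\otimes\Z_\ell$, and let $U_n=(\cO_n\otimes\Z_p)^\times$. We have $\cO_{K,p}^\times/\Z_p^\times=\Sigma\times\Gamma$, where $\Sigma$ is cyclic of order $p+1$ and $\Gamma\cong\Z_p$ is the image of $1+p\cO_{K,p}$. Fix a generator $\gamma$ of $\Gamma$. For $n\geq2$, the restriction of $\chi\in\fX_n$ to $\Gamma$ has order $p^{n-1}$. Put
\[ h_n=\frac1{(p+1)p^{n-1}},\qquad e_n=(p-1)p^{n-2}. \]
Let $\widehat{\Z}^p=\prod_{\ell\neq p}\Z_\ell$, $\hO=\cO_K\otimes\widehat{\Z}^p$ and $\bA=\hO\otimes\Q$. A finite id\`ele of $K$ is written $y=(y^p,y_p)\in\bA^\times\times K_p^\times$, and $\Nm(y)$ is the norm of its ideal. A congruence modulo $p^r$ is a congruence modulo the elements of valuation at least $r$.

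\section{Preliminaries}\label{s.prelim}

This section fixes conventions. We label level structures by $\hO$, so that the id\`eles of $K$ act directly on modular forms.

\subsection{Modular forms}\label{ss.forms}
A modular form of weight $k$ is a function of triples $(E,\alpha,\omega)$, holomorphic at the cusps, in the sense of \cite{Ka73}. Here $\alpha$ is a $\widehat{\Z}^p$-linear isomorphism from $\hO$ to the prime-to-$p$ Tate module of $E$. The function depends only on $\alpha$ modulo some $N\geq3$ prime to $p$. An element $z\in\bA^\times$ acts by
\[ (zf)(\C/\Lambda,\alpha,dw)=f(\C/\Lambda',\alpha z,dw),\qquad \Lambda'=(\Lambda\otimes\Z_{(p)})\cap\alpha(z\hO). \]
This action is through prime-to-$p$ quasi-isogenies, so it is defined over $\Z_{(p)}$.

The Weil pairing indexes the components of the modular curves over $W$ by elements $c\in(\widehat{\Z}^p)^\times$, with $c=1$ for $(\C/\cO_K,\mathrm{id})$. The \emph{sign} of a component is $\eta_K(c)$. The point $(\C/\cO_n,\mathrm{id})$ has $c=p^{-n}$, hence sign $(-1)^n$. An element $z$ multiplies $c$ by $z\bar z/\Nm(z)$, and by class field theory these multipliers form the kernel of $\eta_K$. So $\bA^\times$ preserves signs and is transitive on the components of each sign.

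A basis $b_1,b_2$ of $\hO$ determines a cusp. The Fourier expansion there is
\[ f(\C/(\Z+\Z\tau),\alpha,2\pi i\,dw)=\sum_{\beta\in\Z_{(p)}}a_\beta q^\beta,\qquad \alpha(b_1)=1,\quad\alpha(b_2)=\tau. \]
The bases $b_1,cb_2$ give cusps on all components, of sign $\eta_K(c)$ times a fixed sign. By the $q$-expansion principle, integrality and vanishing modulo $p$ on a component can be read off at one of its cusps.

\subsection{Differential operators}\label{ss.diff}
Let $\delta=\frac1{2\pi i}\big(\partial_\tau+\frac{k}{\tau-\bar\tau}\big)$ be the Maass--Shimura operator in weight $k$. Then $\delta^jf$ has weight $\kappa$, and
\begin{equation}\label{eq.delta-hecke}
\delta^j(zf)=\Nm(z)^j\,z(\delta^jf).
\end{equation}
Let $\uw\subset\cH$ be the Hodge filtration on the first de Rham cohomology. The Gauss--Manin connection and the Kodaira--Spencer isomorphism $\Omega^1\cong\uw^2$ define a derivation $D$ of degree $2$ on $\Sym\cH$, over $W$. In characteristic $p$, let $\cC\subset\cH$ be the image of Frobenius. It is a horizontal line subbundle, and $\uw\to\cH/\cC$ is given by the Hasse invariant $\Ha$. We use the following facts from \cite[\S\S2.3--2.6]{Ka78}; see also \cite[\S1]{BDP}. We suppress a sign that depends only on $j$.
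\begin{enumerate}
\item At a curve with CM by an order of $K$, the value of $\delta^jf$ is the projection of $D^jf$ to $\uw^\kappa$ along the line $H^{0,1}\subset\cH$ on which $K$ acts by conjugation.
\item In characteristic $p$, where $\Ha\neq0$, projecting $D$ along $\cC$ gives a derivation $\theta$ of $\bigoplus_r\uw^r$. It acts as $q\,d/dq$ on Fourier expansions, and $\theta^j\bar f$ is the projection of $D^j\bar f$. In particular $\theta\Ha=0$.
\end{enumerate}

\subsection{Toric periods}\label{ss.periods}
Fix $\psi$ of type $(k+j,-j)$, trivial on $\Z_p^\times$. If $y_p$ is a unit, then $v(\psi(y))=0$. We always take $n\geq2$ so large that $\psi$ is trivial on $U_{n-1}$. For $y\in\A_{K,f}^\times$ put
\[ x_n(y)=\big(\C/(K\cap y\,(\cO_n\otimes\widehat{\Z})),\ y^p,\ \Omega\,dw\big). \]
Let $f$ have weight $k$ and satisfy $zf=\psi(z)^{-1}f$ for $z\in\hO^\times$. Then
\[ F_n(y)=\psi(y)\Nm(y)^j\,\delta^jf(x_n(y)) \]
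depends only on the class of $y$ in $\Pic(\cO_n)$. For $\chi\in\fX_n$, the \emph{toric period} is
\[ P(f,\chi)=\sum_{y\in\Pic(\cO_n)}\chi(y)F_n(y). \]

Let $Z\subset\bA^\times$ consist of the elements whose ideal is stable under conjugation. It is generated by $Z_0=\Z_{(p)}^\times\hO^\times$ and uniformizers at the ramified primes, so $[Z:Z_0]$ is a power of $2$. We call $f$ \emph{toric} if $zf=\psi(z)^{-1}f$ for all $z\in Z$. For $f$ as above this already holds on $Z_0$. Hence
\[ f^\natural=\sum_{z\in Z/Z_0}\psi(z)\,zf \]
is toric, and $P(f^\natural,\chi)=[Z:Z_0]P(f,\chi)$. If $f$ is toric, then by \eqref{eq.delta-hecke} the function $F_n$ factors through
\[ \cG=\A_{K,f}^\times/K^\times Z\,\Z_p^\times. \]

\begin{lemma}\label{lem.group}
The group $\Gamma$ embeds in $\cG$ with finite index. If $z\in\bA^\times$ has finite order in $\cG$, then $z\in Z$.
\end{lemma}
\begin{proof}
The cokernel of $\cO_{K,p}^\times\to\cG$ is a quotient of the class group. An element $a$ of the kernel lies in $b\Z_p^\times$ for some $b\in K^\times$ with conjugation-stable ideal. Then $a/\bar a=b/\bar b$ is a root of unity, and for $a\in1+p\cO_{K,p}$ this forces $a\in\Z_p^\times$.

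Suppose that $z^m\in bZ\Z_p^\times$ with $b\in K^\times$. The component at $p$ shows that $b\in K\cap\Q_p=\Q$. So the ideal of $z^m$, and hence that of $z$, is stable under conjugation.
\end{proof}

Thus the torsion subgroup $\Delta$ of $\cG$ is finite, and $\cG/\Delta=\Gal(K_\infty/K)$.

\section{Local resolvents}\label{s.res}

We compute the valuations of resolvents in the local anticyclotomic tower. For uniformizers in the $\Z_p$-extension the answer is due to \cite{BKO}. We need it for elements of any valuation, and we give a full proof.

\subsection{The ring class tower}
The curve $A_0=\C/\cO_K$ has a model over $W$ whose formal group is a Lubin--Tate $\cO_{K,p}$-module. We take $\Omega\,dw$ to be defined over $W$, which changes $\Omega$ by a unit at most. By Lubin--Tate theory, $\Gal(\overline L/L)$ acts on $T_pA_0$ through a surjection onto $\cO_{K,p}^\times$, and the upper ramification filtration goes to the unit filtration. Let $L_n/L$ be the extension with group $\cO_{K,p}^\times/U_n$, and let $\sigma_a$ be the automorphism given by $a$. For $n\geq1$ a uniformizer of $L_n$ has valuation $h_n$, and we put $\ord_n=v/h_n$.

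Let $n\geq2$, and let $\chi$ be a faithful character of $\Gamma_n=\Gamma/\Gamma^{p^{n-1}}$. For $x\in L_n$ put
\[ \langle x|\chi\rangle=\sum_{a\in\Gamma_n}\chi(a)\sigma_a(x)\in\C_p. \]
This vanishes on $L_{n-1}$, and $\langle\sigma_\gamma x|\chi\rangle=\chi(\gamma)^{-1}\langle x|\chi\rangle$.

\subsection{The valuation of a resolvent}
For $m\in\Z$ write $\{m\}=\lceil m/p\rceil-m/p\in[0,1)$.

\begin{lemma}\label{lem.res}
Let $x\in L_n$.
\begin{enumerate}
\item $v(\langle x|\chi\rangle)\geq v(x)+n/2-1/e_n$.
\item If $x$ is an eigenvector for $\Sigma$ and $p\nmid\ord_nx$, then
\[ v(\langle x|\chi\rangle)=v(x)+n/2-\{\ord_nx\}/e_n. \]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Psi_t=L_{t+1}^\Sigma$, which is cyclic of degree $p^t$ over $L$. Let $\mathfrak p_t$ be its maximal ideal, and put $\phi_t=(p-1)p^{t-1}$. For $t\geq1$, the space $\Psi_t/\Psi_{t-1}$ is a line over the quotient $L(\zeta_{p^t})$ of $L[\gamma]$. The image $M(m)$ of $\mathfrak p_t^m$ in it is a lattice over the discrete valuation ring $W[\zeta_{p^t}]$. The quotient $M(m)/M(m+1)$ has length $0$ if $p\mid m$, and length $1$ otherwise. In the second case every element of order $m$ generates $M(m)$.

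Let $\beta_t$ generate $M(0)$, and let $r_t$ be the valuation of its resolvent for a faithful character of $\Gal(\Psi_t/L)$. Since $\Gal(\overline L/L)$ permutes these characters transitively, $r_t$ does not depend on the character. The resolvent of a generator of $M(m)$ then has valuation
\begin{equation}\label{eq.Mm}
r_t+\frac{m-\lceil m/p\rceil}{\phi_t}=r_t+\frac m{p^t}-\frac{\{m\}}{\phi_t}.
\end{equation}

We claim that $r_s=(s+1)/2$. The elements $1$ and $\gamma^i\beta_t$, for $1\leq t\leq s$ and $0\leq i<\phi_t$, form a $W$-basis of the integers of $\Psi_s$. Consider the matrix of their resolvents for all characters of $\Gal(\Psi_s/L)$. It is block triangular, and its diagonal blocks are rescaled Vandermonde matrices in the primitive $p^t$-th roots of unity. It is also the product of the character table and the matrix of conjugates of the basis. A character of order $p^t>1$ has conductor exponent $t+1$. Taking valuations of determinants and using the conductor-discriminant formula gives
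\[ s+\sum_{t=1}^s\phi_t\Big(r_t+s-t+\frac t2-\frac1{2(p-1)}\Big)=\frac{sp^s}2+\frac12\sum_{t=1}^s\phi_t(t+1). \]
Subtract the same identity for $s-1$ and divide by $\phi_s$. The result is
\[ r_s+\frac s2+\frac1{2(p-1)}=\frac s2+\frac1{2(p-1)}+\frac{s+1}2, \]
which proves the claim.

Finally, $L_1=L(p^{1/(p+1)})$, so a $\Sigma$-eigenvector in $L_n$ has the form $x=p^{i/(p+1)}\beta$ with $\beta\in\Psi_{n-1}$. The order of $\beta$ in $\Psi_{n-1}$ is congruent to $\ord_nx$ modulo $p$. Now \eqref{eq.Mm} with $t=n-1$ gives (2), and gives (1) for eigenvectors. The eigencomponents of any $x$ have valuation at least $v(x)$, so (1) follows in general.
\end{proof}

\section{Modular forms along quasi-canonical lifts}\label{s.qc}

The curves $A_n=\C/\cO_n$ are the quasi-canonical lifts of \cite{Gross}. We compare the values of $\delta^jf$ on them with Laurent series in characteristic $p$. The main result is Proposition \ref{prop.series}, which describes the resolvents of these values by a power series.

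\subsection{The curves $A_n$}
The curve $A_n$, the differential $\omega_n=\Omega\,dw$, the level structure, and the natural isogeny $\varphi_n\colon A_n\to A_{n-1}$ are defined over $L_n$. For $a\in\cO_{K,p}^\times$ we have $\sigma_ax_n(1)=x_n(a)$. We use the models with good reduction. For the valuations in the next lemma, compare \cite[Proposition 5.9]{AI}.

\begin{lemma}\label{lem.An}
Let $n\geq1$.
\begin{enumerate}
\item The Hasse invariant of $A_n$ has valuation $h_n$. Modulo $p^{1-h_n}$, the kernel of $\varphi_n$ is the kernel of Frobenius.
\item The form $\omega_n$ is a generator of $\uw_{A_n}$ times an element of valuation
\[ \sum_{m=1}^n(1-h_m)=n-\frac{p}{p^2-1}+\frac{p^{1-n}}{p^2-1}. \]
\item For $n\geq2$, the line $H^{0,1}\cap\cH(A_n)$ is congruent to $\cC$ modulo $p^{1-h_n-h_{n-1}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h(E)\in[0,1]$ be the truncated valuation of the Hasse invariant, and let $C\subset E$ have order $p$. We recall the theory of the canonical subgroup \cite[Theorems 3.1 and 3.10.7]{Ka73}, \cite[Theorem 3.3]{Buzzard}. If $h(E)\geq p/(p+1)$, then $h(E/C)=1/(p+1)$. If $h(E)<p/(p+1)$ and $C$ is not canonical, then $h(E/C)=h(E)/p$. In both cases $E[p]/C$ is the canonical subgroup of $E/C$. The canonical subgroup of $E$ is the kernel of Frobenius modulo $p^{1-h(E)}$.

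We have $h(A_0)=1$, since $A_0$ is supersingular and defined over $W$. The kernel of the dual isogeny $\varphi_n^\vee$ differs from that of $\varphi_{n-1}$. So (1) follows by induction.

By (1), $\varphi_n^\vee$ is congruent to Verschiebung, so it acts on generators of $\uw$ with valuation $h_n$. Hence $\varphi_n$ acts with valuation $1-h_n$, which gives (2).

Let $\xi_n$ generate $H^{0,1}\cap\cH(A_n)$, and let $c_n$ be the valuation of its image in $\cH/\uw$. Then $c_0=0$, because $\cO_K\otimes W=W\times W$. Assume inductively that $c_{n-1}=h_{n-1}$ if $n\geq2$. Modulo $p^{1-h_n}$, the map $\varphi_n^*$ kills $\uw$ and maps $\cH/\uw$ isomorphically onto $\cC$. So $\varphi_n^*\xi_{n-1}$ is $\xi_n$ times an element of valuation $c_{n-1}$, and $\xi_n$ generates $\cC$ modulo $p^{1-h_n-c_{n-1}}$. The image of $\cC$ in $\cH/\uw$ has valuation $h_n<1-h_n-c_{n-1}$. Thus $c_n=h_n$, and (3) follows.
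\end{proof}

\subsection{Limits in characteristic $p$}\label{ss.limits}
Fix a sign $\epsilon=(-1)^{n_0}$ with $n_0\in\{0,1\}$. From here to the end of Section \ref{ss.proof}, $n$ runs through large integers of the form $n_0+2m$. Let $(E_0,\alpha_0)$ be the reduction of $(A_{n_0},\mathrm{id})$. Let $\cE/R$, with $R=W[[u]]$, be its universal deformation, and let $\omega_u$ be a basis of $\uw_\cE$. The CM structure gives $K\subset B$ and $\cO_{K,p}^\times\subset\Aut(E_0[p^\infty])$.

For $a\in\cO_{K,p}^\times$, multiplication by $p^{-m}$ on $\C$ is a quasi-isogeny from the curve underlying $x_n(a)$ to $A_{n_0}$. It has degree one and is an isomorphism away from $p$. Since the curves are supersingular, it reduces to an isomorphism. Let $x_n'(a)$ be $x_n(a)$ with its level structure multiplied by $p^m$. Then $x_n'(a)$ is a deformation of $(E_0,\alpha_0)$, together with a differential.

Let $u_n$ be the parameter of $x'_n(1)$, and write $\omega_n=d_n\omega_u(u_n)$. The Hasse invariant has a simple zero, so $v(u_n)=h_n$. By Lemma \ref{lem.An}(2),
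\begin{equation}\label{eq.wn}
w_n:=v(d_n^{-\kappa})=-\kappa n+\frac{\kappa p}{p^2-1}-\frac{\kappa p^{1-n}}{p^2-1}.
\end{equation}

Let $R_{(p)}$ be the localization of $R$ at the prime ideal $(p)$. Put $\widetilde V=R_{(p)}\,\omega_u^\kappa$ and $V=\widetilde V/p=\F((u))\,\omega_u^\kappa$. The \emph{order} of an element of $V$ is the $u$-adic order of its coefficient. Evaluation at $x_n'(1)$ is given by
\[ \ev_n(\Phi\,\omega_u^\kappa)=d_n^{-\kappa}\Phi(u_n)\in L_n, \]
which makes sense for large $n$. If $\tilde s\in\widetilde V$ lifts an element of order $i$, then $v(\ev_n\tilde s)=w_n+ih_n$ for large $n$.

\begin{definition}
Two sequences in $\C_p$ \emph{agree at level $r_n$}, written $x_n\sim x_n'$, if
\[ p^n\big(v(x_n-x_n')-r_n\big)\longrightarrow+\infty. \]
A sequence $x_n$ has \emph{limit} $s\in V$ if $x_n\sim\ev_n\tilde s$ at level $w_n$ for a lift $\tilde s$ of $s$.
\end{definition}

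By the preceding formula, the choice of lift does not matter, and a limit is unique.

An automorphism $g$ of $E_0[p^\infty]$ acts on sections of powers of $\uw$ by $(gs)(X,\rho)=s(X,g\rho)$. It fixes $\Ha$. It commutes with $\theta$ up to a factor in $\F_p^\times$. Indeed, $\cH$, its connection, $\uw$ and $\cC$ depend only on the $p$-divisible group, and $g$ scales the polarization by a unit. For $a\in\cO_{K,p}^\times$ put $a\star s=a^{-\kappa}as$. This defines an action of $\Sigma\times\Gamma$ on $\widetilde V$ and $V$ that preserves $\ker\theta\subset V$.

\begin{lemma}\label{lem.limits}\hfill
\begin{enumerate}
\item For $\tilde s\in\widetilde V$ we have $\sigma_a(\ev_n\tilde s)=\ev_n(a\star\tilde s)$.
\item Let $f$ be a form of weight $k$ over $L$ that is integral on the component of $(E_0,\alpha_0)$. Then $\delta^jf(x_n'(a))=\sigma_a\delta^jf(x_n'(1))$ lies in $L_n$ and has limit $a\star\theta^j\bar f$.
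\item Every $s\in\ker\theta$ is the limit of a sequence $x_n\in L_{n-1}$. Moreover $\ord_nd_n\equiv-1\pmod p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Multiplication by $a$ is an isomorphism from the $p$-divisible group of $x_n'(1)$ to that of $x_n'(a)=\sigma_ax_n'(1)$. It reduces to $a$ on $E_0[p^\infty]$ and multiplies the differential by $a$.

(2) The first assertion follows from \S\ref{ss.diff}(1), and by (1) we may then take $a=1$. Complete $\omega_u$ to a basis $\omega_u,\eta_u$ of $\cH$, and write $D^jf=\sum_i\Phi_i\,\omega_u^{\kappa-i}\eta_u^i$ with $\Phi_i\in R$. Projection along $\cC$ sends $\eta_u$ to $\bar r\omega_u$ for some $r\in u^{-1}R$. At $A_n$, projection along $H^{0,1}$ sends $\eta_u$ to $r_n\omega_u$ for some $r_n\in L_n$. By Lemma \ref{lem.An}(3), $v(r_n-r(u_n))\geq1-O(p^{-n})$. Hence, at level $w_n$,
\[ \delta^jf(x_n'(1))=d_n^{-\kappa}\sum_i\Phi_i(u_n)r_n^i\sim\ev_n\Big(\sum_i\Phi_ir^i\omega_u^\kappa\Big). \]
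The last sum lifts $\theta^j\bar f$.

(3) Let $(\cE',\omega'_u)$ be the twist of $(\cE,\omega_u)$ by the Frobenius of $W$. By Lemma \ref{lem.An}(1), $\varphi_n$ induces an isomorphism $A_{n-1}\cong A_n^{(p)}=\cE'(u_n^p)$ modulo $p^{1-h_n}$. In particular $A_{n-1}$ is a deformation of $E_0^{(p)}$ over the integers of $L_{n-1}$. By universality, $A_{n-1}=\cE'(u')$ with $u'\in L_{n-1}$ and $u'\equiv u_n^p$ modulo $p^{1-h_n}$.

Write $\omega_{n-1}=d'\omega_u'(u')$ with $d'\in L_{n-1}$, and write $(\varphi_n^\vee)^*\omega_u(u_n)=b\,\omega_u'(u')$. Then $d_nb=pd'$. Let $H\in R$ lift $\Ha/\omega_u^{p-1}$. Since $\varphi_n^\vee$ is congruent to Verschiebung, $b\equiv H(u_n)$ modulo $p^{1-h_n}$. So $\ord_nb=1$, which gives the congruence for $\ord_nd_n$.

The element $\Ha^{-\kappa}\omega_u^{p\kappa}=\overline H^{-\kappa}\omega_u^\kappa$ is a basis of $V$ killed by $\theta$. Therefore
\begin{equation}\label{eq.ker}
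\ker\theta=\F((u^p))\,\overline H^{-\kappa}\omega_u^\kappa.
\end{equation}
Lift $s$ to $\tilde s=\Phi(u^p)H^{-\kappa}\omega_u^\kappa$ with $\Phi\in R[1/u]$. At level $w_n$ we have
\[ \ev_n\tilde s=\Phi(u_n^p)(d_nH(u_n))^{-\kappa}\sim\Phi(u')(pd')^{-\kappa}\in L_{n-1}.\qedhere \]
\end{proof}

\subsection{Resolvents as power series}\label{ss.series}
Let $\chi_n$ be any sequence of faithful characters of $\Gamma_n$. For $s\in V$ put $\rho_n(s)=\langle\ev_n\tilde s|\chi_n\rangle$. From now on, $\sim$ denotes agreement at level $w_n+n/2$. Lemma \ref{lem.res}(1) shows that
\begin{equation}\label{eq.res-limit}
\langle x_n|\chi_n\rangle\sim\rho_n(s)\quad\text{whenever $x_n\in L_n$ has limit $s$.}
\end{equation}
Thus, up to $\sim$, the map $\rho_n$ is well defined and linear. By Lemma \ref{lem.limits},
\begin{equation}\label{eq.rho}
\rho_n(\gamma\star s)\sim\chi_n(\gamma)^{-1}\rho_n(s),\qquad\rho_n(s)\sim0\ \text{ for }s\in\ker\theta.
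\end{equation}
For $G\in\F[[T]]$, let $[G]\in W[[T]]$ be any lift.

\begin{proposition}\label{prop.series}
Let $S_1,\dots,S_l\in V$ lie in a single $\Sigma$-eigenspace. There are $s_0\in V$, $c\in\Q$ and $G_1,\dots,G_l\in\F[[T]]$, all independent of $(\chi_n)$, such that:
\begin{enumerate}
\item $v(\rho_n(s_0))=w_n+n/2+c/p^n$ for large $n$;
\item $\rho_n(S_i)\sim[G_i](\chi_n(\gamma)^{-1}-1)\,\rho_n(s_0)$;
\item $G_i\neq0$ if $\theta S_i\neq0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $V'$ be the eigenspace. Lemma \ref{lem.limits}(1) also holds in weight zero, and $u_n$ is a uniformizer of $L_n$. So $\Sigma$ acts faithfully on $u\F[[u]]/u^2$. Consequently the orders of the nonzero elements of $V'$ form one full class modulo $p+1$.

Call an integer $i$ in this class \emph{regular} if $p\nmid i+\kappa$. By \eqref{eq.ker}, every other integer in the class is the order of an element of $V'\cap\ker\theta$. Since $\ker\theta$ is closed, any element of $V'\setminus\ker\theta$ is congruent modulo $V'\cap\ker\theta$ to an element of regular order.

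Let $s\in V'$ have regular order $i$, and lift it to a $\Sigma$-eigenvector $\tilde s$. Then $\ord_n(\ev_n\tilde s)\equiv i+\kappa\pmod p$. Lemma \ref{lem.res}(2) gives, for large $n$,
\begin{equation}\label{eq.regular}
v(\rho_n(s))=w_n+\frac n2+ih_n-\frac{\{i+\kappa\}}{e_n}.
\end{equation}
This increases by exactly $1/e_n$ when $i$ is replaced by the next regular integer. To see this, note that $(p+1)h_n=(1-1/p)/e_n$. If $p\nmid i+\kappa+1$, the step in $i$ is $p+1$ and $\{i+\kappa\}$ drops by $1/p$. Otherwise the step is $2(p+1)$ and $\{i+\kappa\}$ rises by $(p-2)/p$.

Choose a regular integer $i_0$ below the orders of all the $S_i$. Let $i_0<i_1<\cdots$ be the regular integers from there on, and take $s_0\in V'$ of order $i_0$. Then (1) holds. Put $s_m=(\gamma-1)^m\star s_0$. Since $v(\chi_n(\gamma)-1)=1/e_n$, \eqref{eq.rho} gives
\[ v(\rho_n(s_m))=v(\rho_n(s_0))+m/e_n \]
for large $n$. By \eqref{eq.rho} and \eqref{eq.regular}, $s_m$ is therefore congruent modulo $\ker\theta$ to an element of $V'$ of order exactly $i_m$.

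Let $S$ be one of the $S_i$. Cancelling leading terms in turn, we find $c_0,c_1,\ldots\in\F$ with the following property. For every $M$, the element $S-\sum_{m<M}c_ms_m$ is congruent modulo $\ker\theta$ to an element of order at least $i_M$. Put $G=\sum c_mT^m$. If $G=0$, then $S\in\ker\theta$, which proves (3).

For fixed $M$ and large $n$, Lemma \ref{lem.res}(1) and \eqref{eq.rho} show that the two sides of (2) differ by an element of valuation at least $v(\rho_n(s_0))+(M-1)/e_n$. Since $M$ is arbitrary, (2) follows.
\end{proof}

\section{The valuation theorem for toric periods}\label{s.main}

We now state the general formula. We deduce it from Theorem \ref{main.indep} in \S\ref{ss.proof}, and we prove Theorem \ref{main.indep} in \S\ref{ss.indep}.

\subsection{Statement}
\begin{theorem}\label{thm.periods}
Let $f$ be a toric modular form over $\overline{\Q}$, and let $\epsilon$ be a sign. Choose a cusp on each component of sign $\epsilon$. Suppose that all Fourier coefficients of $f$ at these cusps have valuation at least $\mu\in\Q$, and that equality holds for some $a_\beta$ with $\beta\in\Z_{(p)}^\times$. Then there is $\lambda\in\Q$ such that, for all large $n$ with $(-1)^n=\epsilon$ and all $\chi\in\fX_n$,
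\[ v(P(f,\chi))=\frac n2-\kappa n+\frac{\kappa p}{p^2-1}+\mu+\frac\lambda{p^n}. \]
\end{theorem}

\subsection{Proof of Theorem \ref{thm.periods}}\label{ss.proof}
After scaling we may assume that $\mu=0$. The form $f$ is defined over a finite extension of $L$ with uniformizer $\varpi$. Write $f=\sum_i\varpi^if_i$, where the finitely many $f_i$ are defined over $L$ and are integral on the components of sign $\epsilon$. On those components $\bar f=\bar f_0$.

\emph{Step 1: passage to the limit.} Since $p$ is inert, every class in $\cG$ has a representative $y$ with $y_p$ a unit. By \eqref{eq.delta-hecke},
\[ F_n(y)=\psi(y)\,\delta^j(y^pf)(x_n(y_p))=\iota_n\psi(y)\sum_i\varpi^i\,\delta^j(y^pf_i)(x_n'(y_p)). \]
Here $\iota_n$ is the root of unity by which $p^{-m}\in\hO^\times$ acts on $f$. By Lemma \ref{lem.limits}(2), the sequence $\iota_n^{-1}F_n(y)$ has limit
\[ s(y)=\overline{\psi(y)}\ y_p\star\theta^j(y^p\bar f)\in V, \]
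where the bar denotes reduction. Limits are unique, so $s(y)$ depends only on the class of $y$ in $\cG$. For $a\in\cO_{K,p}^\times$ we have
\begin{equation}\label{eq.equiv}
s(ay)=\overline{\psi(a)}\ a\star s(y).
\end{equation}

Take any sequence $\chi_n\in\fX_n$, and form $\rho_n$ with the characters $\psi\chi_n$ of $\Gamma_n$. Applying \eqref{eq.res-limit} to each $f_i$ gives
\begin{equation}\label{eq.orbit}
\iota_n^{-1}\sum_{a\in\Gamma_n}\chi_n(a)F_n(ay)\sim\rho_n(s(y)).
\end{equation}
Let $p^r$ be the index of $\Gamma$ in $\cG/\Delta$. Choose $y_0\in\cG$ with $y_0^{p^r}\equiv\gamma$ modulo $\Delta$, and put
\[ S_i=\sum_{t\in\Delta}s(y_0^it),\qquad 0\leq i<p^r. \]
The group $\Sigma$ maps into $\Delta$. By \eqref{eq.equiv}, the $S_i$ thus lie in a single $\Sigma$-eigenspace.

\emph{Step 2: some $\theta S_i$ is nonzero.} By hypothesis, $\theta^{j+1}\bar f\neq0$ on some component of sign $\epsilon$. Since $\bA^\times$ is transitive on these components, $\theta s(y)\neq0$ for some $y$. By \eqref{eq.equiv}, we may take $y$ in one of the cosets $y_0^i\Delta$. Choose representatives $(z_t,a_t)\in\bA^\times\times\cO_{K,p}^\times$ for the elements $y_0^it$ of this coset.

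We check that the $a_t$ satisfy the hypothesis of Theorem \ref{main.indep}. Suppose that $a_t/a_{t'}=xb$ with $x\in\Q_p^\times$ and $b\in B^\times$. Then $b$ commutes with $K$, so $b\in K^\times$, and we may assume $x\in\Z_p^\times$. Hence $t/t'$ is represented by an element of $\bA^\times$. It has finite order, so $t=t'$ by Lemma \ref{lem.group}.

Now suppose that $\theta S_i=0$. Then
\[ \sum_tc_t\,a_t\big(\theta^{j+1}(z_t\bar f)\big)=0\quad\text{for some }c_t\in\F^\times. \]
Over a finite extension of $\F((u))$, choose a section $\mathfrak h$ of $\uw$ with $\mathfrak h^{p-1}=\Ha$. Dividing by $\mathfrak h^{\kappa+2}$ gives a relation $\sum_tc_tH_t=0$ in which
\[ H_t^{p-1}=a_t(R_t),\qquad R_t=\big(\theta^{j+1}(z_t\bar f)\big)^{p-1}/\Ha^{\kappa+2}. \]
Each $R_t$ is a rational function on the component of $(E_0,\alpha_0)$. So $H_t$ is algebraic over the field generated over $\F$ by the $j$-invariant of $\cE_{a_t}$. By the relation, it is also algebraic over the field generated by the other $j$-invariants. Theorem \ref{main.indep} now forces $H_t\in\F$, so $R_t$ is constant. But $R_t$ vanishes at the cusps, so $R_t=0$ for all $t$. This contradicts the choice of the coset.

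\emph{Step 3: conclusion.} Put $\zeta_n=\chi_n(y_0)$, a root of unity of order $p^{n-1+r}$. The group $\Pic(\cO_n)$ surjects onto $\cG/\Gamma^{p^{n-1}}$, and the kernel is a $2$-group. By \eqref{eq.orbit} and Proposition \ref{prop.series}, a unit multiple of $P(f,\chi_n)$ agrees at level $w_n+n/2$ with
\[ \sum_i\zeta_n^i\rho_n(S_i)\sim[G](\zeta_n^{-1}-1)\,\rho_n(s_0),\qquad G=\sum_{i=0}^{p^r-1}(1+T)^{-i}G_i(T^{p^r}). \]
Here we have dropped $\psi(\gamma)$, which is a fixed root of unity of $p$-power order.

The $(1+T)^{-i}$ form a basis of $\F[[T]]$ over $\F[[T^{p^r}]]$, and some $G_i$ is nonzero by Step 2. So $G\neq0$. For large $n$ we conclude that
\[ v(P(f,\chi_n))=w_n+\frac n2+\frac c{p^n}+\frac{\ord_TG}{p^re_n}. \]
The sequence $\chi_n$ was arbitrary, and $c$ and $G$ do not depend on it. Together with \eqref{eq.wn}, this proves the theorem.\qed

\subsection{Proof of Theorem \ref{main.indep}}\label{ss.indep}
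For an ordinary elliptic curve $E$ over a field $F$ of characteristic $p$, let $\nu_E$ be the character by which the Galois group acts on $T_pE(\overline F)\cong\Z_p$. Statements close to the following lemma are in \cite{ChaiFam}.

\begin{lemma}\label{lem.unitroot}
Let $F$ be finitely generated over $\F$. Let $E$ and $E'$ be ordinary elliptic curves over $F$, and suppose that the $j$-invariant of $E$ is not in $\F$. If $\nu_E/\nu_{E'}$ has finite order, then $E$ and $E'$ are isogenous over $\overline F$.
\end{lemma}
\begin{proof}
Enlarge $F$ so that $\nu_E=\nu_{E'}$. Spread the curves out to ordinary families over a smooth geometrically connected variety $S$ over a finite field. The ratio of the two characters is then trivial on the geometric fundamental group. So there is $c\in\Z_p^\times$ such that the unit roots of Frobenius at every closed point $x$ satisfy $\pi_x=c^{\deg x}\pi'_x$. In particular $c$ is algebraic.

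Suppose that $c$ is not a root of unity. If $\Q(\pi_x)=\Q(\pi_x')$, then $\pi_x$ and $\pi_x'$ generate the same ideal of this imaginary quadratic field. Their ratio would be a root of unity, which is excluded. So the two fields generate a biquadratic field. None of its nontrivial automorphisms fixes $\pi_x/\pi_x'$, and hence $\Q(\pi_x)\subset\Q(c)$ for all $x$.

On the other hand, the fibers of $E$ realize all but finitely many $j$-invariants in $\F$. By Deuring's theorem, infinitely many fields occur as $\Q(\pi_x)$. This is a contradiction.

So $c$ is a root of unity, and after extending the finite field we have $c=1$. The two families then have the same traces of Frobenius. By the Chebotarev density theorem and Zarhin's semisimplicity and isogeny theorems \cite{Zarhin}, they are isogenous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.indep}]
Let $F=\F((u))$, and let $E_i$ be the generic fiber of $\cE_{g_i}$. Each $E_i$ is ordinary, with transcendental $j$-invariant. Choose level $N$ structures, with $N\geq3$ prime to $p$. We obtain a point $\eta\in Y(N)^m(F)$. Let $Y\subset Y(N)^m_\F$ be its Zariski closure, with function field $F_0\subset F$. The $E_i$ descend to $F_0$, and we let $\nu_i$ be the associated characters of the Galois group of $F_0$. We assume that $\dim Y<m$ and derive a contradiction.

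\emph{Step 1: a formal subtorus.} All the $\cE_{g_i}$ have the same $p$-divisible group $X$. Choose bases for the Tate modules of the \'etale parts of $X_{\overline F}$ and of its dual. They give Serre--Tate coordinates $q_1,\dots,q_m$ \cite[Theorem 2.1]{Ka81}, which identify the completion of $Y(N)^m_{\overline F}$ at $\eta$ with $\widehat{\mathbb G}_m^m$. Let $\widehat Y\subset\widehat{\mathbb G}_m^m$ be the completion of $Y_{\overline F}$. For $a\in(\Z_p^\times)^m$, let $T_a$ be the image of $z\mapsto(z^{a_1},\dots,z^{a_m})$.

The Taylor map $\F[[u]]\to\overline F[[t]]$, $u\mapsto u+t$, defines an $\overline F[[t]]$-point of $\widehat Y$. The $m$ curves at this point have the same $p$-divisible group, so their coordinates are all equal to a single series $q(t)$. We have $q(t)\neq1$, because the $j$-invariants vary with $t$. Substitution of $q(t)$ is therefore injective on $\overline F[[z-1]]$. It follows that $T_{(1,\dots,1)}\subset\widehat Y$.

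\emph{Step 2: its Galois conjugates.} An automorphism $\sigma$ of $\overline F/F_0$ fixes $\eta$ and preserves $\widehat Y$. By the functoriality of Serre--Tate coordinates, it acts semilinearly on the completed local ring and sends $q_i$ to $q_i^{\nu_i(\sigma)^2}$. Let $M\subset(\Z_p^\times)^m$ be the image of $(\nu_1^2,\dots,\nu_m^2)$. Then $T_a\subset\widehat Y$ for all $a\in M$.

Let $\mathcal Z\subset\widehat Y$ be the reduced Zariski closure of the union of these subtori. It is stable under $\Z_p^\times$. So each of its finitely many irreducible components is stable under an open subgroup of $\Z_p^\times$. Chai's rigidity theorem \cite[Theorem 4.3]{ChaiRig} says that a reduced irreducible closed formal subscheme of a formal torus with this property is a formal subtorus.

Each component has dimension less than $m$, and each $T_a$ lies in one of them. Thus $M$ is covered by finitely many hyperplanes of $\Q_p^m$. One of them contains a coset of an open subgroup of $M$. By linear independence of characters, $\nu_i^2=\nu_{i'}^2$ on an open subgroup for some $i\neq i'$. By Lemma \ref{lem.unitroot}, there is an isogeny $E_{i'}\to E_i$ over $\overline F$.

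\emph{Step 3: specialization.} The Galois group of $F$ acts trivially on the prime-to-$p$ Tate modules. So the isogeny is defined over $F$, and it extends to $\F[[u]]$. It induces an endomorphism $\phi$ of $X$. Over $F$, this acts on the connected and \'etale parts by scalars $x,x'\in\Z_p$, so $(\phi-x)(\phi-x')=0$.

The ring $\End(X)$ embeds in the domain $\End(E_0[p^\infty])$. Hence $\phi$ is a nonzero scalar. If $b\in B^\times$ is the special fiber of the isogeny, then $bg_{i'}=\phi g_i$. This gives $g_ig_{i'}^{-1}\in\Q_p^\times B^\times$, contrary to the hypothesis.
\end{proof}

\section{Applications to $L$-values}\label{s.L}

For each of Theorems \ref{main.hecke} and \ref{main.rs}, it remains to find a toric form whose periods give the $L$-values, and to compute the least valuation of its Fourier coefficients.

\subsection{Proof of Theorem \ref{main.rs}}
Choose a generator $t$ of $\fN^{-1}/\cO_K$, and view $f$ as the form $(E,\alpha,\omega)\mapsto f(E,\alpha(t),\omega)$. The hypothesis on $\psi$ says that $zf=\psi(z)^{-1}f$ for $z\in\hO^\times$. We use the explicit Waldspurger formula \cite[Theorem 5.4]{BDP} for the order $\cO_n$. With our normalization of periods, it reads
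\[ P(f,\chi)^2=C\,p^n\vol(\C/\cO_n)^{-\kappa}\,\frac{(k+j-1)!\,j!\,\pi^{\kappa-1}L(f,\psi^{-1}\chi^{-1},0)}{\Omega^{2\kappa}}. \]
Up to sign, $C$ is the product of a power of $2$, the number of units of $K$, $|\mathrm{disc}\,K|^{1/2}$, $(p+1)/(p-1)$, and the inverse of the constant $w(f,\psi\chi)$ of loc.\ cit. This last constant is built from the Atkin--Lehner pseudo-eigenvalue of $f$, a power of $N$, a generator of an ideal prime to $p$, and character values at ideals prime to $p$. So $v(C)=0$. The valuation in Theorem \ref{main.rs} is therefore
\begin{equation}\label{eq.rs}
2v(P(f^\natural,\chi))+(\kappa-1)n.
\end{equation}

Choose a basis $b_1,b_2$ of $\hO$ such that $b_1/N$ represents $t$ and $b_1$ is a uniformizer at each ramified prime. Let $z_d$ be a product of uniformizers at the primes dividing $d$. At each of the cusps $b_1,cb_2$, the expansion of $f^\natural$ is
\[ \sum_{d\mid\mathrm{disc}\,K}\psi(z_d)f(d\tau). \]
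It is integral, and its coefficient of $q$ is $1$. So Theorem \ref{thm.periods} applies to both signs with $\mu=0$. Substituting in \eqref{eq.rs} proves Theorem \ref{main.rs}.\qed

\subsection{A toric Eisenstein series}
Let $\psi$ be as in Theorem \ref{main.hecke}. Choose a split prime $\ell_0$ at which $\psi$ is unramified. Let $S$ consist of $\ell_0$ and the primes $\ell\neq p$ at which $K$ or $\psi$ is ramified. Let $S^-\subset S$ be the subset of non-split primes. Choose a basis $b_1,b_2$ of $\hO$ that consists of the two idempotents at each split prime of $S$. Define a Schwartz function $\Phi=\prod_{\ell\neq p}\Phi_\ell$ on $\bA$ by
\[ \Phi_\ell=\begin{cases}
1_{\cO_{K,\ell}}&\ell\notin S,\\
\psi_\ell\cdot1_{\cO_{K,\ell}\setminus\ell\cO_{K,\ell}}&\ell\in S^-,\\
\psi_\ell\cdot1_{\cO_{K,\ell}^\times}&\ell\in S\setminus S^-,\ \ell\neq\ell_0,
\end{cases} \]
and, for $\ell=\ell_0$, by
\[ \Phi_\ell(x_1b_1+x_2b_2)=\big(1_{\Z_\ell}-\ell^{-1}1_{\ell^{-1}\Z_\ell}\big)(x_1)\cdot1_{\Z_\ell^\times}(x_2). \]
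Put
\[ G(\C/\Lambda,\alpha,dw)=(k-1)!\sum_{0\neq w\in\Lambda\otimes\Z_{(p)}}\frac{\Phi(\alpha^{-1}w)}{w^k|w|^{2s}}\bigg|_{s=0}. \]
This is a finite combination of classical Eisenstein series. It is holomorphic even for $k=2$, since $\int\Phi=0$. The classical formula for its derivatives (see \cite{Ka76}) is
\begin{equation}\label{eq.kronecker}
\delta^jG(\C/\Lambda,\alpha,dw)=\frac{(k+j-1)!\,\pi^j}{\vol(\C/\Lambda)^j}\sum_{w\neq0}\frac{\Phi(\alpha^{-1}w)\,\bar w^j}{w^{k+j}|w|^{2s}}\bigg|_{s=0}.
\end{equation}
An element $z\in\bA^\times$ acts on such series by replacing $\Phi$ with $\Phi(z^{-1}\,\cdot\,)$. Let $G_0$ be defined like $G$, but with $\psi_\ell1_{\cO_{K,\ell}^\times}$ at the ramified primes. Then $G=G_0^\natural$, so $G$ is toric.

Put $\mu_S=\sum_{\ell\in S^-}\mu_\ell(\psi)$, and let $\mathcal L(\chi)$ be the normalized $L$-value in Theorem \ref{main.hecke}.

\begin{lemma}\label{lem.eis-period}
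There is $c\in\Q$ such that, for all large $n$ and all $\chi\in\fX_n$,
\[ v(P(G,\chi))=v(\mathcal L(\chi))-nj+\mu_S-\mu(\psi)+c/p^n. \]
\end{lemma}
\begin{proof}
Let $\Phi_p$ be the characteristic function of $\cO_n\otimes\Z_p$. The lattice of $x_n(y)$ has covolume $p^n\Nm(y)\vol(\C/\cO_K)$, and $\bar w^j/w^{k+j}=\psi(w)^{-1}$. Substitute $x=y^{-1}w$ in \eqref{eq.kronecker} and sum over $y$. We find that $P(G,\chi)$ is a $v$-adic unit times
\[ \frac{(k+j-1)!\,\pi^j}{p^{nj}\Omega^\kappa}\prod_\ell\ \sum_{x\in K_\ell^\times/(\cO_n\otimes\Z_\ell)^\times}\Phi_\ell(x)\,(\psi\chi)(x)^{-1}\Nm(x)^{-s}\ \bigg|_{s=0}. \]

The factor at $p$ is $1$. Indeed, the non-units of $\cO_n\otimes\Z_p$ are stable under $U_{n-1}$, on which $\psi\chi$ is nontrivial. At $\ell\notin S$ we get the usual Euler factor. At $\ell\in S\setminus\{\ell_0\}$ we get $1$ or $2$, because $\chi$ is trivial on $Z$. At $\ell_0$ we get the Euler factor at one prime $\mathfrak l\mid\ell_0$, multiplied by $1-\ell_0^{-1}\psi\chi(\mathfrak l)$.

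Thus the product is $L(\psi^{-1}\chi^{-1},0)$ times a power of $2$ and finitely many factors of two kinds. The first kind is $1-\psi(\mathfrak l)^{-1}$, for $\mathfrak l\mid\ell\in S^-$ with $\psi_\ell$ unramified. These have total valuation $\mu_S-\mu(\psi)$.

The second kind is $1-b\chi(\mathfrak l)^{\pm1}$, with $\mathfrak l$ split and $b$ a fixed unit. By Lemma \ref{lem.group}, $\mathfrak l$ is nontrivial in $\cG/\Delta$. For large $n$ such a factor has valuation $0$ if $v(b-1)=0$, and valuation $v(\chi(\mathfrak l)-1)$ otherwise. The latter is a fixed rational multiple of $p^{-n}$.
\end{proof}

\subsection{Proof of Theorem \ref{main.hecke}}
Let $\A_\Q^p=\widehat{\Z}^p\otimes\Q$. Let $\mathbf e$ be the character $x\mapsto e^{2\pi ix}$ of $\A_\Q^p/\widehat{\Z}^p=\Z_{(p)}/\Z$, and give $\Z_\ell$ measure $1$. Put
\[ \widetilde\Phi(d,r)=\int_{\A_\Q^p}\Phi(xb_1+rb_2)\,\mathbf e(dx)\,dx. \]
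The factor of $\widetilde\Phi$ at $\ell_0$ is the characteristic function of $\Z_{\ell_0}^\times\times\Z_{\ell_0}^\times$. So Poisson summation produces no constant term, and the expansion of $G$ at the cusp $b_1,cb_2$ is
\[ 2(-1)^k\sum_{\substack{d,r\in\Z_{(p)}\\ d,r>0}}\widetilde\Phi(d,cr)\,d^{k-1}q^{dr}. \]
In particular $G$ is defined over $\overline{\Q}$. Since $d^{k-1}=\prod_\ell\psi_\ell(d)|d|_\ell$, the coefficient of $q^\beta$ is
\begin{equation}\label{eq.coeff}
2(-1)^k\sum_{i=0}^{v(\beta)}\Big(\frac{\psi_p(p)}p\Big)^i\cdot\prod_{\ell\neq p}W_\ell(c\beta),
\end{equation}
where
\[ W_\ell(y)=\sum_{d\in\Q_\ell^\times/\Z_\ell^\times}\widetilde\Phi_\ell(d,y/d)\,\psi_\ell(d)|d|_\ell. \]
The factor at $p$ is integral because $v(\psi_p(p))=k$. It equals $1$ if $v(\beta)=0$.

\begin{lemma}\label{lem.whittaker}
The minimum of $v(W_\ell(y))$ over $y\in\Q_\ell^\times$ is $\mu_\ell(\psi)$ if $\ell\in S^-$, and is $0$ otherwise.
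\end{lemma}
\begin{proof}
For $\ell\notin S$ we have $W_\ell(y)=\sum_{i=0}^{\ord_\ell y}(\psi_\ell(\ell)/\ell)^i$. For $\ell=\ell_0$ we have $W_\ell=1_{\Z_\ell^\times}$. At the other split primes of $S$, the value $W_\ell(y)$ is a unit times $\int_{\Z_\ell^\times}\psi_1(x)\mathbf e(yx)\,dx$, where $\psi_1$ is the first component of $\psi_\ell$. This is integral, and for suitable $y$ it is a Gauss sum of valuation $0$.

Let $\ell\in S^-$, and put $h(x)=\psi_\ell(xb_1+b_2)$. The sets $d(\cO_{K,\ell}\setminus\ell\cO_{K,\ell})$ partition $K_\ell^\times$. A change of variables therefore gives
\[ W_\ell(y)=\psi_\ell(y)|y|_\ell\,I(y),\qquad I(y)=\int_{\ell^{-M}\Z_\ell}h(x)\mathbf e(yx)\,dx\quad(M\gg0). \]
Here $M$ can be chosen uniformly for $y$ in a compact set. The same integral vanishes if $h$ is replaced by $1$, so $v(I(y))\geq\mu_\ell(\psi)$.

Suppose that every $I(y)$ lies in the ideal $\mathfrak a=\{v>\mu_\ell(\psi)\}$. Let $g$ be the difference of the characteristic functions of two small balls of equal radius. Its Fourier transform has compact support in $\Q_\ell^\times$, so Fourier inversion gives $\int gh\in\mathfrak a$. Thus $h$ is constant modulo $\mathfrak a$.

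For large $|x|$ we have $h(x)=\psi_\ell(x)\psi_\ell(b_1)$, and hence $\psi_\ell\equiv1$ on $\Q_\ell^\times$. Every element of $K_\ell^\times$ is a $\Q_\ell^\times$-multiple of $b_1$ or of some $xb_1+b_2$. So $\psi_\ell\equiv1$ modulo $\mathfrak a$ on all of $K_\ell^\times$. This contradicts the definition of $\mu_\ell(\psi)$.
\end{proof}

By \eqref{eq.coeff} and Lemma \ref{lem.whittaker}, all the coefficients have valuation at least $\mu_S$. Choose $y\in(\A_\Q^p)^\times$ that is a unit outside $S$ and attains the minimum at each $\ell\in S$. Write $y=c\beta$ with $c\in(\widehat{\Z}^p)^\times$ and $0<\beta\in\Z_{(p)}^\times$. At the cusp $b_1,cb_2$, the coefficient of $q^\beta$ has valuation exactly $\mu_S$. So Theorem \ref{thm.periods} applies, with $\mu=\mu_S$, to the sign $\epsilon$ of this cusp. By Lemma \ref{lem.eis-period},
\[ v(\mathcal L(\chi))=\frac n2-\kappa n+nj+\frac{\kappa p}{p^2-1}+\mu(\psi)+\frac{\lambda_\epsilon}{p^n}, \]
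which is the formula of Theorem \ref{main.hecke}.

Finally, suppose that $\psi$ is not residually self-dual. The reduction of $\ell\mapsto\psi(\ell\cO_K)/\ell$ is a Dirichlet character different from $\eta_K$. The residue classes of the inert primes generate the group on which these characters are defined. So there is an inert prime $\ell\notin S\cup\{p\}$ at which this character is not $-1$, and then $W_\ell(\ell)$ is a unit.

Multiply the $\ell$-component of $y$ by $\ell$. The new coefficient still has valuation $\mu_S$. Viewing $\eta_K$ as an id\`ele class character, we have $\eta_K(c)=\eta_K(y)$, and this has changed sign. The argument therefore applies to $-\epsilon$ as well.\qed

\begin{thebibliography}{99}

\bibitem{AI} F.~Andreatta and A.~Iovita, \emph{Katz type $p$-adic $L$-functions for primes $p$ non-split in the CM field}, Comment. Math. Helv.; arXiv:1905.00792.

\bibitem{BDP} M.~Bertolini, H.~Darmon and K.~Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013), 1033--1148.

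\bibitem{BHKO} A.~Burungale, W.~He, S.~Kobayashi and K.~Ota, \emph{Hecke $L$-values, definite Shimura sets and mod $\ell$ non-vanishing}, arXiv:2408.13932.

\bibitem{BKO} A.~Burungale, S.~Kobayashi and K.~Ota, \emph{The $p$-adic valuation of local resolvents, generalized Gauss sums and anticyclotomic Hecke $L$-values of imaginary quadratic fields at inert primes}, arXiv:2507.08221.

\bibitem{Buzzard} K.~Buzzard, \emph{Analytic continuation of overconvergent eigenforms}, J. Amer. Math. Soc. 16 (2003), 29--55.

\bibitem{ChaiFam} C.-L.~Chai, \emph{Families of ordinary abelian varieties: canonical coordinates, $p$-adic monodromy, Tate-linear subvarieties and Hecke orbits}, preprint, 2003.

\bibitem{ChaiRig} C.-L.~Chai, \emph{A rigidity result for $p$-divisible formal groups}, Asian J. Math. 12 (2008), 193--202.

\bibitem{Finis} T.~Finis, \emph{The $\mu$-invariant of anticyclotomic $L$-functions of imaginary quadratic fields}, J. Reine Angew. Math. 596 (2006), 131--152.

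\bibitem{Greenberg} R.~Greenberg, \emph{On the critical values of Hecke $L$-functions for imaginary quadratic fields}, Invent. Math. 79 (1985), 79--94.

\bibitem{Gross} B.~Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. 84 (1986), 321--326.

\bibitem{Hida} H.~Hida, \emph{The Iwasawa $\mu$-invariant of $p$-adic Hecke $L$-functions}, Ann. of Math. 172 (2010), 41--137.

\bibitem{HK} S.~Howe and C.~Klevdal, \emph{Admissible pairs and $p$-adic Hodge structures II: The bi-analytic Ax-Lindemann theorem}, arXiv preprint, 2023.

\bibitem{HsNV} M.-L.~Hsieh, \emph{On the non-vanishing of Hecke $L$-values modulo $p$}, Amer. J. Math. 134 (2012), 1503--1539.

\bibitem{HsMu} M.-L.~Hsieh, \emph{On the $\mu$-invariant of anticyclotomic $p$-adic $L$-functions for CM fields}, J. Reine Angew. Math. 688 (2014), 67--100.

\bibitem{HsRS} M.-L.~Hsieh, \emph{Special values of anticyclotomic Rankin--Selberg $L$-functions}, Doc. Math. 19 (2014), 709--767.

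\bibitem{Ka73} N.~Katz, \emph{$p$-adic properties of modular schemes and modular forms}, in Lecture Notes in Math. 350, Springer, 1973, 69--190.

\bibitem{Ka76} N.~Katz, \emph{$p$-adic interpolation of real analytic Eisenstein series}, Ann. of Math. 104 (1976), 459--571.

\bibitem{Ka78} N.~Katz, \emph{$p$-adic $L$-functions for CM fields}, Invent. Math. 49 (1978), 199--297.

\bibitem{Ka81} N.~Katz, \emph{Serre--Tate local moduli}, in Lecture Notes in Math. 868, Springer, 1981, 138--202.

\bibitem{Kriz} D.~Kriz, \emph{Supersingular $p$-adic $L$-functions, Maass--Shimura operators and Waldspurger formulas}, Ann. of Math. Studies 212, Princeton, 2021.

\bibitem{Sinnott} W.~Sinnott, \emph{On the $\mu$-invariant of the $\Gamma$-transform of a rational function}, Invent. Math. 75 (1984), 273--282.

\bibitem{Zarhin} Yu.~Zarhin, \emph{Endomorphisms of abelian varieties over fields of finite characteristic}, Izv. Akad. Nauk SSSR Ser. Mat. 39 (1975), 272--277.

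\end{thebibliography}
\end{document}
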